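\documentclass[preprint,3p,times]{elsarticle}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\begin{frontmatter}
\title{The full Lyapunov spectrum from the poles of a non Hermitian Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the imaginary parts of the poles of a non Hermitian Hamiltonian, in units of $\hbar$, are asymptotically distributed as the Lyapunov exponents of the classical linear dynamics generated by its non Hermitian part. Neither ergodicity nor hyperbolicity is assumed. The proof needs a polynomial bound on the resolvent, which we establish almost surely in two models. For Hamiltonian flows this gives an exact formula for the Kolmogorov--Sinai entropy in terms of poles. For damped waves on any closed manifold it gives a Weyl law for the decay rates, which answers questions of Sj\"ostrand and of Klein for almost every real symmetric damping of high finite smoothness.
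\end{abstract}
\end{frontmatter}

\section{Introduction}

Open quantum systems are often described by non Hermitian Hamiltonians, whose complex eigenvalues, or \emph{poles}, give the energies and lifetimes of quasi-stationary states \cite{moiseyev}. Classical instability is measured by the Lyapunov exponents, and the Pesin theorem turns these into the Kolmogorov--Sinai (KS) entropy \cite{pesin}. The two sets of numbers are known to be related near an isolated unstable orbit \cite{gs}, and through bounds on the widths in chaotic scattering \cite{gr,nz}. Gomez \cite{gomez} proposed a global relationship,
\begin{equation}\label{old}
\sum_{\sigma_i>0}\sigma_i=\frac1{t_0}\log\Big(\frac1N\sum_{j=1}^N e^{2\gamma_jt_0/\hbar}\Big),
\end{equation}
where the $\sigma_i$ are the exponents, the $\gamma_j$ are the imaginary parts of the poles, and $t_0$ is a time of order $\log(1/\hbar)$. Its derivation is heuristic and it involves only the sum of the exponents. The closest rigorous results concern damped waves. There most decay rates lie \emph{between} the extreme exponents, as shown by Sj\"ostrand \cite{sj00} for scalar waves and by Klein \cite{klein} for vector waves. Sj\"ostrand asked whether a random perturbation makes the rates follow a Weyl law given by the time averages of the damping \cite{sj10}. Klein asked whether, for an ergodic flow, the rates concentrate on the individual exponents and are shared equally among them \cite[Questions 1 and 2]{klein}.

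Here we replace \eqref{old} by a theorem that gives the whole Lyapunov spectrum: for every continuous $\varphi$,
\begin{equation}\label{main}
\lim_{\hbar\to0}\frac1N\sum_{j=1}^N\varphi\Big(\frac{\gamma_j}{\hbar}\Big)=\frac1m\int_\Gamma\sum_{i=1}^m\varphi(\sigma_i(x))\,d\mu(x).
\end{equation}
It holds whenever the resolvent is polynomially bounded, and we prove that this bound is typical. Section 2 fixes the classical and quantum settings. Section 3 derives \eqref{main}. Section 4 applies it to Hamiltonian flows and to damped waves. Section 5 compares the results with the theory of resonances, and Section 6 lists conclusions and open problems. The technical lemmas are proved in the appendices.

\section{Preliminaries}

\subsection{Lyapunov exponents and Pesin theorem}

Let $\Gamma$ be a closed manifold and $T_t$ the flow of a vector field $X$ that preserves a probability measure $\mu$. Let $B$ be a function on $\Gamma$ with values in the complex $m\times m$ matrices. We write $|f|_r$ for the $C^r$ norm, and we take $X$ and $B$ of class $C^{r+1}$, with $r$ as in Section 2.2. Constants $C$ may change from line to line. Define
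\begin{equation}\label{cocycle}
\partial_tG_t(x)=B(T_tx)G_t(x),\qquad G_0=I,\qquad g_t=G_t^\dagger G_t .
\end{equation}
The identity $G_{t+s}(x)=G_t(T_sx)G_s(x)$ and the Gronwall inequality give
\begin{equation}\label{transport}
\partial_tg_t=\mathcal Lg_t,\qquad \mathcal Lf=Xf+B^\dagger f+fB,\qquad |g_t|_{r+1}\le Ce^{C|t|}.
\end{equation}

We use the two-sided Oseledets theorem \cite{ruelle}. For almost every $x$ there are exponents $\sigma_1(x)\ge\dots\ge\sigma_m(x)$ and a splitting of $\mathbb C^m$ into subspaces on each of which $t^{-1}\log\|G_tv\|$ tends to one exponent as $t\to\pm\infty$. The limits $\lim_{t\to+\infty}g_{\pm t}^{1/2t}$ exist and have eigenvalues $e^{\pm\sigma_i}$. Their eigenvectors with eigenvalue at most $e^{\pm\sigma}$ span the sum of the subspaces with $\pm(\sigma_i-\sigma)\le0$. We call $\nu$ the distribution of the exponents, so that the right side of \eqref{main} is $\int\varphi\,d\nu$.

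If $\mu$ is smooth and $G_t=DT_t$ is the tangent dynamics, the Pesin theorem \cite{pesin} reads
\begin{equation}\label{pesin}
h_{KS}=\int_\Gamma\sum_{\sigma_i>0}\sigma_i(x)\,d\mu(x).
\end{equation}

\subsection{Quantization and non Hermitian quantum dynamics}

Let $\hat H$ be a family of $N\times N$ matrices indexed by $\hbar\to0$, with poles $E_j=\hbar\omega_j+i\gamma_j$ counted with algebraic multiplicity. Put $\hat U_t=e^{-it\hat H/\hbar}$. The example to keep in mind is the quantization of $H+i\hbar B$, with $H$ real and scalar. We use the norm $\|A\|_2=(\Tr A^\dagger A/\bar N)^{1/2}$, where $\bar N=N$ unless another normalization is specified.

The link with the classical dynamics is a linear map $\Op$ from matrix functions of class $C^r$ on $\Gamma$, for some fixed $r$, to $N\times N$ matrices. We require $\Op(f)\ge0$ when $f\ge0$, and the following standard properties.
\begin{itemize}
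\item[(H0)] $N+\|\hat H\|\le\hbar^{-C}$ and $\|\hat H-\hat H^\dagger\|\le C\hbar$.
\item[(H1)] $\|\Op(I)-I\|_2\le C\hbar$ and
$\big\|\frac i\hbar\big(\hat H^\dagger\Op(f)-\Op(f)\hat H\big)-\Op(\mathcal Lf)\big\|_2\le C\hbar|f|_{r+1}$.
\item[(H2)] If the $f_\hbar$ are uniformly bounded, tend to $0$ in $L^2(\mu)$ and satisfy $|f_\hbar|_r\le\hbar^{-1/4}$, then $\|\Op(f_\hbar)\|_2\to0$.
\item[(H3)] For each smooth Hermitian $f$, the eigenvalue distribution of $\Op(f)$ converges to that of $f(x)$, with $x$ distributed by $\mu$.
\end{itemize}
By (H0) one has $\|\hat U_t\|\le e^{C|t|}$ and $|\gamma_j|\le C\hbar$.

We say that $\hat H$ is \emph{tame} if there is $\kappa$ such that, for small $\hbar$ and all $0<\rho\le1$,
\begin{equation}\label{tame}
\|(\hat H-z)^{-1}\|\le(\hbar\rho)^{-\kappa}\quad\text{whenever}\quad\min_j|z-E_j|\ge\rho .
\end{equation}
This holds, for instance, if $\hat H$ is diagonalizable and the projectors $|j\rangle\langle\widetilde j|$ built from its right and left eigenvectors have norms bounded by a power of $1/\hbar$. The next two lemmas are proved in \ref{appA}.

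\begin{lemma}\label{egorov}
Under (H0) and (H1), $\|\hat U_t^\dagger\hat U_t-\Op(g_t)\|_2\le C\hbar e^{C|t|}$ for all real $t$.
\end{lemma}

\begin{lemma}\label{growth}
Assume (H0).
\begin{itemize}
\item[(a)] If $\int_{|z|\le\|\hat H\|+2}\|(\hat H-z)^{-1}\|^{1/2}d^2z\le\hbar^{-C}$, then $\hat H$ is tame.
\item[(b)] If $\hat H$ is tame and $\sigma\in\mathbb R$, there is $\kappa'$ such that
$\|\hat U_{\pm t}v\|\le\hbar^{-\kappa'}e^{(\pm\sigma+\hbar)t}\|v\|$
for all $t\ge0$ and all $v$ in the spectral subspace of the poles with $\pm(\gamma_j/\hbar-\sigma)\le0$.
\end{itemize}
\end{lemma}

\section{Lyapunov exponents in a non Hermitian quantum dynamics}

Lemma \ref{egorov} controls the evolution up to a \emph{small} multiple of $\log(1/\hbar)$. Lemma \ref{growth} shows that the poles take over after a \emph{large} multiple. We bridge the two regimes with a convexity property of the norm.

Assume (H0)--(H2). Fix $\sigma\in\mathbb R$ and $\delta\ge0$ with $\nu([\sigma-\delta,\sigma+\delta])=0$. Let $t=t(\hbar)\to\infty$ with $t\le c\log(1/\hbar)$, and put
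\[
\hat S=e^{-\sigma t}\hat U_t,\qquad f_\pm=e^{\mp2\sigma t}g_{\pm t}.
\]
By Lemma \ref{egorov} and \eqref{transport} we can fix $c>0$ so small that
\begin{equation}\label{short}
\|(\hat S^{\pm1})^\dagger\hat S^{\pm1}-\Op(f_\pm)\|_2\to0
\end{equation}
and that the auxiliary symbols $u$ and $\phi_\pm$ below have $C^r$ norms $o(\hbar^{-1/4})$.

For almost every $x$, the Oseledets theorem says that each eigenvalue of $f_\pm(x)$ either tends to $0$ or grows faster than $e^{2\delta t}$. The spectral projector of the growing eigenvalues converges to an orthogonal projector $P_\pm(x)$. The kernels of $P_+$ and $P_-$ are the sums of the Oseledets subspaces with exponents below and above $\sigma$, respectively. They intersect trivially, so $P_++P_-$ is positive definite.

\begin{lemma}\label{convex}
Fix an integer $k\ge1$. There is a subspace $\mathcal V_k$ of codimension $o(\bar N)$ such that, for $v\in\mathcal V_k$, the numbers $b_j=\|\hat S^jv\|^2$ satisfy
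\begin{equation}\label{conv}
b_{j+1}+b_{j-1}\ge2e^{2\delta t}\,b_j,\qquad|j|<k .
\end{equation}
\end{lemma}

\begin{proof}
Let $f=e^{-2\delta t}(f_++f_-)$. Since $P_++P_->0$, the least eigenvalue of $f$ tends to infinity almost everywhere. Hence $u=4(1+f)^{-1}$ is bounded and tends to $0$ in $L^2(\mu)$, and (H2) gives $\|\Op(u)\|_2\to0$. Everywhere on $\Gamma$ one has $f+u\ge3$. The positivity of $\Op$, (H1) and \eqref{short} then give
\[
e^{-2\delta t}\big(\hat S^\dagger\hat S+(\hat S^{-1})^\dagger\hat S^{-1}\big)\ge3+\hat D,\qquad\hat D=\hat D^\dagger,\qquad\|\hat D\|_2\to0 .
\]
The spectral subspace $\mathcal V_1$ on which $\hat D\ge-1$ has codimension at most $\bar N\|\hat D\|_2^2$, and on it \eqref{conv} holds for $j=0$. Take $\mathcal V_k=\bigcap_{|j|<k}\hat S^{-j}\mathcal V_1$.
\end{proof}

\begin{lemma}\label{count}
Assume also (H3), with $\bar N=N$. Let $\nu_+=\nu((\sigma,\infty))$ and $\nu_-=\nu((-\infty,\sigma))$. For each fixed $k\ge1$ there are subspaces $\mathcal F_\pm$, of dimension at least $(\nu_\pm-o(1))N$, on which $\|\hat S^{\pm k}v\|\ge\|v\|$.
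\end{lemma}

\begin{proof}
The symbol $\phi_+=f_+(4+f_+)^{-1}$ is bounded, converges to $P_+$ in $L^2(\mu)$, and satisfies $f_+\ge4\phi_+$. Choose smooth, uniformly bounded Hermitian symbols $\psi_\hbar\to P_+$ in $L^2(\mu)$. We let them vary so slowly with $\hbar$ that $|\psi_\hbar|_r=o(\hbar^{-1/4})$ and that, by (H3), the eigenvalue distribution of $\Op(\psi_\hbar)$ converges to that of $P_+$. The latter has mass $\nu_+$ at $1$ and the rest at $0$. By \eqref{short}, and (H2) applied to $\phi_+-\psi_\hbar$,
\[
\hat S^\dagger\hat S\ge4\Op(\psi_\hbar)+\hat D',\qquad\|\hat D'\|_2\to0 .
\]
By the Hoffman--Wielandt inequality, $\hat D'$ does not change the limiting distribution. So $b_1\ge b_0$ on a subspace of dimension at least $(\nu_+-o(1))N$. Let $\mathcal F_+$ be its intersection with $\mathcal V_k$. There the sequence $b_j$ is convex by \eqref{conv}, so $b_k\ge b_0$. The same argument with $\hat S^{-1}$ and $\phi_-=f_-(4+f_-)^{-1}$ gives $\mathcal F_-$.
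\end{proof}

We can now state the main result.

\begin{theorem}\label{thm}
\begin{itemize}
\item[(a)] Assume (H0)--(H3). Let $t_0\to\infty$ with $t_0=O(\log(1/\hbar))$, and let $s_j$ be the singular values of $\hat U_{t_0}$. Then the distribution of the numbers $t_0^{-1}\log s_j$ converges to $\nu$. Consequently $\limsup N^{-1}\sum_j\varphi(\gamma_j/\hbar)\le\int\varphi\,d\nu$ for every convex $\varphi$.
\item[(b)] If in addition $\hat H$ is tame, then \eqref{main} holds for every continuous $\varphi$.
\item[(c)] If $\hat H$ is tame and (H0)--(H2) hold with some normalization $\bar N$, then for every $\eta>0$
\[
\#\{j:\dist(\gamma_j/\hbar,\supp\nu)\ge\eta\}=o(\bar N).
\]
\end{itemize}
\end{theorem}

\begin{proof}
(a) Let $\sigma$ not be an atom of $\nu$, and take $\delta=0$. Choose $k$ so large that $t=t_0/k\le c\log(1/\hbar)$. By Lemma \ref{count}, at least $(\nu_+-o(1))N$ of the $s_j$ are $\ge e^{\sigma t_0}$, and at least $(\nu_--o(1))N$ are $\le e^{\sigma t_0}$. As $\nu_++\nu_-=1$ and $\sigma$ ranges over a dense set, the distributions converge. The last claim follows because the numbers $\log s_j$ majorize the numbers $t_0\gamma_j/\hbar$, by the Weyl inequalities \cite{simon}.

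(b) Keep $\sigma$ and $\delta=0$, and take $t=c\log(1/\hbar)$ and $\eta>0$. On the spectral subspace of the poles with $\gamma_j/\hbar\le\sigma-\eta$, Lemma \ref{growth}(b) gives
\[
\|\hat S^kv\|\le\hbar^{kc(\eta-\hbar)-\kappa'}\|v\| .
\]
If $kc\eta>\kappa'$ and $\hbar$ is small, this subspace meets $\mathcal F_+$ only at $0$. Hence at least $(\nu_+-o(1))N$ poles have $\gamma_j/\hbar>\sigma-\eta$. Reversing time, at least $(\nu_--o(1))N$ poles have $\gamma_j/\hbar<\sigma+\eta$. Since $\eta$ is arbitrary, the distribution of the $\gamma_j/\hbar$ converges to $\nu$. All these measures live in a fixed interval, and \eqref{main} follows.

(c) Let $\dist(\sigma,\supp\nu)\ge\eta$, and take $\delta=\eta/2$ and $t=c\log(1/\hbar)$. For $v\in\mathcal V_k$, \eqref{conv} shows that $b_1$ or $b_{-1}$ is at least $e^{2\delta t}b_0$. It also shows that $b_j\ge e^{2\delta t}b_{j-1}$ implies $b_{j+1}\ge e^{2\delta t}b_j$, and likewise backwards. Therefore $\max(b_k,b_{-k})\ge e^{2\delta kt}b_0$. On the spectral subspace of the poles with $|\gamma_j/\hbar-\sigma|\le\delta/3$, Lemma \ref{growth}(b) gives instead $b_{\pm k}\le\hbar^{-2\kappa'}e^{\delta kt}b_0$ for small $\hbar$. If $kc\delta>2\kappa'$, this subspace meets $\mathcal V_k$ only at $0$, so its dimension is $o(\bar N)$. Finitely many such intervals cover the values of $\gamma_j/\hbar$ to be counted.
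\end{proof}

Inequality \eqref{conv} is a quantum version of the quadratic form criteria for hyperbolicity \cite{lewowicz}. The passage from $t$ to $kt$ is in the spirit of the avalanche principle \cite{avalanche}.

\section{The models and results}

\subsection{Typical functions}

On a closed connected Riemannian manifold of dimension $d$, let $\Lambda=\sqrt{-\Delta}$ have eigenvalues $\Omega_j$ and real orthonormal eigenfunctions $\varphi_j$. With independent standard real Gaussian variables $\xi_j$, set
\begin{equation}\label{field}
\zeta=\sum_j(1+\Omega_j)^{-s}\xi_j\varphi_j,\qquad s>\ell+d .
\end{equation}
By the Weyl law and the Sobolev embedding, $\zeta\in C^\ell$ almost surely. It does not depend on $\hbar$. For any smooth real $w\ne0$ one can write
\begin{equation}\label{line}
\zeta=\zeta'+\xi w,
\end{equation}
where $\xi$ is Gaussian, independent of $\zeta'$, with standard deviation $\|(1+\Lambda)^sw\|_{L^2}^{-1}$. The same holds for a diagonal matrix of independent copies of $\zeta$, with $w$ diagonal.

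\subsection{KS--entropy of a Hamiltonian flow}

Let $\Gamma$ be a closed quantizable symplectic manifold of dimension $2M$, with normalized Liouville measure $\mu$, and let $T_t$ be the flow of a real Hamiltonian $H$. Let $\mathsf Q$ be the Berezin--Toeplitz quantization \cite{cp}, with $\hbar=1/n$. On the torus $\mathbb T^{2M}$ we may instead use the Weyl quantization \cite{bdb}, with $\hbar=1/2\pi n$. Consider
\begin{equation}\label{model}
\hat H=\mathsf Q(H)\otimes I_m+i\hbar\,\mathsf Q(B).
\end{equation}
On the torus, the choice $m=2M$ and $B=JH''$ gives $G_t=DT_t$, where $J$ is the symplectic matrix and $H''$ the Hessian. On a general $\Gamma$, complete the tangent bundle to a trivial bundle and extend $DT_t$ by metric parallel transport on the complement. This is again of the form \eqref{cocycle}, and it only adds zero exponents. In both situations we call $B$ the \emph{tangent generator}. Tangent variables were used to obtain exponents from a classical spectral problem in \cite{gozzi}.

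We treat two cases.
\begin{itemize}
\item[(I)] \emph{Every system, with vanishing noise.} $H$ and $B$ are arbitrary smooth functions, and we add $\hbar^K\hat V$ to \eqref{model}, for any fixed $K\ge2$. Here $\hat V=N^{-1}\sum_\alpha\xi_\alpha W_\alpha$, with $W_\alpha$ a Hilbert--Schmidt orthonormal basis of the Hermitian matrices and $\xi_\alpha$ independent standard Gaussians.
\item[(II)] \emph{Almost every system, with no noise.} $\Gamma=\mathbb T^{2M}$, $\mathsf Q$ is the Weyl quantization, $B=JH''$ and $H=H_0+\varepsilon\zeta$. Here $\varepsilon>0$ and $H_0\in C^\ell$ are arbitrary, and $\ell\ge2M+7$.
\end{itemize}

\begin{lemma}\label{compact}
In both cases, almost surely, $\hat H$ satisfies (H0)--(H3) and is tame.
\end{lemma}

The proof is in \ref{appB}. It leads to the joint law of energies and widths.

\begin{theorem}\label{entropy}
In cases (I) and (II), almost surely, for every continuous $\varphi$ on $\mathbb R^2$,
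\begin{equation}\label{joint}
\lim_{\hbar\to0}\frac1N\sum_j\varphi\Big(\re E_j,\frac{\gamma_j}\hbar\Big)=\frac1m\int_\Gamma\sum_i\varphi\big(H(x),\sigma_i(x)\big)\,d\mu(x).
\end{equation}
If $B$ is the tangent generator, then for any $t_0=t_0(\hbar)\to\infty$,
\begin{equation}\label{KS}
h_{KS}=\lim_{\hbar\to0}\frac mN\sum_{\gamma_j>0}\frac{\gamma_j}\hbar=\lim_{\hbar\to0}\frac m{2t_0N}\sum_{j=1}^N\log\big(1+e^{2\gamma_jt_0/\hbar}\big).
\end{equation}
\end{theorem}

\begin{proof}
For real $\theta$, the matrix $(1+i\hbar\theta)\hat H$ is tame. Up to $O(\hbar^2)$ it has the form \eqref{model} with $B+\theta H$ in place of $B$, so it satisfies (H0)--(H3) with that generator. Since $H$ is conserved, the new exponents are $\sigma_i+\theta H$. The new poles have imaginary parts $\gamma_j+\hbar\theta\re E_j$. Theorem \ref{thm}(b) for all $\theta$ and the Cram\'er--Wold theorem give \eqref{joint}. The first equality in \eqref{KS} is \eqref{pesin} together with \eqref{main} for $\varphi(y)=\max(y,0)$. The second holds because $(2t_0)^{-1}\log(1+e^{2t_0y})$ is within $(2t_0)^{-1}\log2$ of $\max(y,0)$.
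\end{proof}

\subsection{Decay rates of damped waves}

Let $\mathcal M$ be a closed connected smooth Riemannian manifold of dimension $d$, and let $a$ be a real symmetric $m\times m$ matrix function on it. The equation $(\partial_t^2-\Delta+2a\partial_t)u=0$ has modes $e^{-i\tau t}v$. The nonzero eigenfrequencies $\tau_j$ are, with multiplicity, the nonzero eigenvalues of
\begin{equation}\label{K}
\mathcal K=\begin{pmatrix}0&\Lambda\\ \Lambda&-2ia\end{pmatrix}\quad\text{on }L^2\oplus L^2,
\end{equation}
which generates the evolution of $(\Lambda u,i\partial_tu)$. The classical data are the unit cosphere bundle $\Gamma=S^*\mathcal M$, the unit speed geodesic flow, the Liouville probability $\mu$, and $B=-a$. For $m=1$ the exponent is minus the time average of $a$.

For $1\le L\le R$, let $\mathcal E$ be the span of the generalized eigenvectors with $R<\re\tau_j\le R+L$. Put $\hbar=1/R$ and $\hat H=\hbar\mathcal K|_{\mathcal E}$, so that $\gamma_j/\hbar=\im\tau_j$. The next two lemmas are proved in \ref{appC} and \ref{appD}.

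\begin{lemma}\label{waveH}
There is $\ell_0\ge2d$, depending only on $\mathcal M$, such that for $a\in C^{\ell_0}$ the family $\hat H$ satisfies (H0)--(H2) with $\bar N=LR^{d-1}$. If $L\to\infty$, then $N$ is comparable to $\bar N$ and (H3) holds.
\end{lemma}

\begin{lemma}\label{waveT}
Let $\ell\ge\ell_0$, let $a_0\in C^\ell$ be real symmetric, and let $\varepsilon>0$. Put $a=a_0+\varepsilon\diag(\zeta_1,\dots,\zeta_m)$, with independent copies of \eqref{field}. Almost surely, $\hat H$ is tame for every choice of $L=L(R)$.
\end{lemma}

\begin{theorem}\label{waves}
For $a$ as in Lemma \ref{waveT}, the following hold almost surely as $R\to\infty$, with $\nu$ the distribution of the exponents of $B=-a$.
\begin{itemize}
\item[(a)] For every $\eta>0$,
\[
\#\{j:R<\re\tau_j\le R+1,\ \dist(\im\tau_j,\supp\nu)\ge\eta\}=o(R^{d-1}).
\]
\item[(b)] If $L\to\infty$, however slowly, and $L\le R$, the distribution of the $\im\tau_j$ with $R<\re\tau_j\le R+L$ converges to $\nu$. The same is true for $0<\re\tau_j\le R$.
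\end{itemize}
\end{theorem}

\begin{proof}
By the two lemmas, Theorem \ref{thm}(c) applies with $L=1$, and Theorem \ref{thm}(b) applies when $L\to\infty$. The last assertion follows by summing over dyadic windows.
\end{proof}

\subsection{Limit cases}

If the flow is ergodic, the exponents are constant and $\nu=m^{-1}\sum_i\delta_{\sigma_i}$. The poles then gather on at most $m$ horizontal lines, each of which receives a share proportional to the multiplicity of its exponent. At the other extreme, if all the exponents vanish, as for the tangent dynamics of an integrable system, then $\gamma_j=o(\hbar)$ for all but $o(N)$ poles.

Tameness cannot be dropped from Theorem \ref{thm}(b). Take $\Gamma=\mathbb T^2$, $m=1$, $H=0$ and $B=e^{2\pi iq}+e^{2\pi ip}$. The exponent is $\re B$, so $\supp\nu=[-2,2]$. The Weyl quantization $\mathsf Q(B)$ is the sum of the clock and shift matrices of size $n$. These commute up to a primitive $n$-th root of unity, which gives the familiar identity $\mathsf Q(B)^n=2I$. Hence $|\gamma_j|/\hbar\le2^{1/n}$ and \eqref{main} fails. By case (I), a random Hermitian term of size $\hbar^K$ restores it.

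\section{A discussion in the light of quantum resonance theory}

We recall the closest earlier results and compare each with ours.

\begin{itemize}
\item \emph{Volume growth \cite{gomez}: formula \eqref{old} is obtained by following the trace of an evolving phase space cell up to a logarithmic time.}

That time scale is the one that appears in Section 3. The formula itself, however, cannot hold in general. Under \eqref{main}, the lower limit of its right side as $\hbar\to0$ and $t_0\to\infty$ is at least $2\max\supp\nu$. For the tangent generator with two degrees of freedom one has $h_{KS}=\int\sigma_1d\mu$, so this is at least twice the entropy. Formula \eqref{KS} makes the correction: the logarithm is taken pole by pole, before averaging.

\item \emph{Periodic orbits and pressure \cite{gs,gr,nz}: the exponents determine the resonances generated by one hyperbolic orbit, and a topological pressure bounds the widths for a hyperbolic trapped set.}

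These results concern scattering and are not contained in ours. Theorem \ref{entropy} concerns the bulk of the poles on a compact phase space. It is an equality, and it allows regular and chaotic regions to coexist.

\item \emph{Concentration in a band \cite{sj00,klein}: for every smooth Hermitian damping, all but $o(R^{d-1})$ eigenfrequencies in a unit window have imaginary part near the convex hull of $\supp\nu$. There are finer upper bounds for scalar damping in negative curvature \cite{anan,gong}, and analogues for maps \cite{schenck}.}

Theorem \ref{waves}(a) replaces the convex hull by the support, and part (b) gives the exact proportions. For an ergodic flow these are positive answers to Questions 1 and 2 of \cite{klein}, for almost every real symmetric $C^\ell$ damping. (The sign convention for $\tau$ in \cite{klein} is opposite to ours.) That paper reports Question 1 as settled only on the circle, and Question 2 as open even there.

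\item \emph{Weyl laws for decay rates: these have been studied in radially symmetric domains \cite{al} and on Zoll manifolds \cite{hitrik}, and proved in analytic integrable systems with two degrees of freedom, for bands bounded by Diophantine tori \cite{hs}.}

Theorem \ref{waves}(b) puts no condition on the geodesic flow or on the dimension. For $m=1$ it is the Weyl law in terms of time averages asked for in \cite{sj10}.

\item \emph{Random perturbations \cite{hager,sj09,vogel,oltman}: after a small random perturbation, the eigenvalues follow the distribution of the complex principal symbol.}

Here the principal symbol is real, so those laws say nothing at the scale $\hbar$ of the widths. In operator algebras, the singular values of high powers determine the radial part of the Brown measure \cite{haagerup}, and Gaussian noise that vanishes slowly enough selects that measure \cite{sniady}. Our noise may be any power of $\hbar$, or a fixed function. Our tameness proofs borrow the fractional moments of Aizenman and Molchanov \cite{am}. The use of complex symmetry for multiplicative perturbations goes back to \cite{sj09}.
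\end{itemize}

\section{Conclusions}

We have proved that the poles of a tame non Hermitian Hamiltonian reproduce the classical Lyapunov spectrum, Eq.~\eqref{main}. The main consequences are these.
\begin{itemize}
\item \emph{KS--entropy from poles:} Eq.~\eqref{KS} is exact for every smooth Hamiltonian on a closed quantizable phase space, after a random perturbation of size $\hbar^K$. On the torus it holds with no perturbation for almost every $C^\ell$ Hamiltonian.
\item \emph{Damped waves:} for almost every real symmetric $C^\ell$ damping on any closed manifold, the decay rates obey a Weyl law given by the exponents.
\item \emph{Beyond the Ehrenfest time:} with no randomness and no tameness, the singular values of the evolution follow the Lyapunov spectrum at every fixed multiple of $\log(1/\hbar)$.
\end{itemize}
We obtain no rate of convergence. The almost sure statements for fixed functions use finite smoothness, and for waves they use that $a$ is real. Whether Theorem \ref{waves} holds for every smooth Hermitian damping remains open.

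\appendix

\section{Proof of Lemmas \ref{egorov} and \ref{growth}}\label{appA}

\begin{proof}[Proof of Lemma \ref{egorov}]
By \eqref{transport}, the derivative in $t'$ of $\hat U_{t'}^\dagger\Op(g_{t-t'})\hat U_{t'}$ is $\hat U_{t'}^\dagger\hat D\hat U_{t'}$, where $\hat D$ is the remainder in (H1) for $f=g_{t-t'}$. For $t'$ between $0$ and $t$ its norm $\|\cdot\|_2$ is at most $C\hbar e^{C|t|}$. Integrate from $0$ to $t$ and use $\|\Op(I)-I\|_2\le C\hbar$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{growth}]
(a) The function $\|(\hat H-z)^{-1}\|^{1/2}$ is subharmonic away from the poles. If $z$ is at distance at least $\rho$ from them and $|z|\le\|\hat H\|+1$, the mean value inequality bounds it by $\hbar^{-C}/\pi\rho^2$. For larger $|z|$ it is at most $1$.

(b) Take the upper sign. Some $y\in(\hbar\sigma,\hbar\sigma+\hbar^2)$ lies at distance at least $\hbar^2/(2N+2)$ from all the $\gamma_j$. Take a rectangle with top side on $\im z=y$ that encloses the poles below this line, with its other sides at distance at least $1$ from the poles. By (H0) we may take its perimeter to be at most $\hbar^{-C}$. Then
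\[
\hat U_tv=\frac1{2\pi i}\oint e^{-itz/\hbar}(z-\hat H)^{-1}v\,dz .
\]
On the contour $|e^{-itz/\hbar}|\le e^{(\sigma+\hbar)t}$, and \eqref{tame} bounds the resolvent by a fixed power of $1/\hbar$. For the lower sign apply this to $-\hat H$.
\end{proof}

\section{Proof of Lemma \ref{compact}}\label{appB}

\emph{The hypotheses.} In the Berezin--Toeplitz case take $\Op=\mathsf Q$. On the torus, the Weyl quantization sends $e_k=e^{2\pi ik\cdot x}$ to unitary matrices $\hat e_k$ of size $n^M$ with
\[
\hat e_k\hat e_l=e^{-i\pi k\cdot Jl/n}\hat e_{k+l},\qquad\hat e_k^\dagger=\hat e_{-k},\qquad\hat e_{k+2nl}=\hat e_k .
\]
The trace of $\hat e_k$ vanishes unless $k\in n\mathbb Z^{2M}$, and the $\hat e_k$ with $k\in\{0,\dots,n-1\}^{2M}$ form an orthogonal basis of matrices. Here take for $\Op$ the positive anti-Wick quantization, $\Op(e_k)=e^{-\pi^2\hbar|k|^2}\hat e_k$ \cite{bdb}. In both cases $\|\Op(f)\|\le C|f|_0$, $\Op(I)=I$, and
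\begin{align*}
&\|\mathsf Q(f)-\Op(f)\|+\Big\|\tfrac i\hbar[\mathsf Q(H),\Op(f)]-\Op(Xf)\Big\|\le C\hbar|f|_r,\\
&\|\Op(f)\Op(g)-\Op(fg)\|\le C\hbar|f|_r|g|_r,\\
&\Big|\tfrac1N\Tr\Op(f)-\tfrac1m\textstyle\int\tr f\,d\mu\Big|\le C\hbar|f|_r .
\end{align*}
For Berezin--Toeplitz operators this is \cite[Theorem 1.1]{cp}, with $r=3$. On the torus it follows by Taylor expansion of the factors above, with $r=2M+4$, because the Fourier coefficients obey $\sum_k(1+|k|)^3|f_k|\le C|f|_r$.

These estimates give (H0) and (H1). They give $\|\Op(f)\|_2^2\le C\|f\|_{L^2}^2+C\hbar|f|_r^2$, hence (H2). They also give the limit of $N^{-1}\Tr\Op(f)^k$ for each $k$, hence (H3). In case (I), the Chebyshev inequality and the Borel--Cantelli lemma show that almost surely $\|\hat V\|\le\|\hat V\|_\HS\le2$ for large $n$. So the noise does not affect the hypotheses.

\emph{Tameness.} Fix $z$ and let $\mathcal R=(\hat H-z)^{-1}$. We set $\mathcal R=0$ when $z$ is a pole, which does not affect integrals in $z$. Call $W$ \emph{admissible} if $\hat H=\hat H'+\xi W$, where $\xi$ is a real Gaussian independent of $\hat H'$ with standard deviation at least $\hbar^C$. Given $\hat H'$, the polynomial $\det(\hat H-z)$ in $\xi$ either vanishes identically or has at most $N$ roots $y_j$. Differentiating its logarithm twice gives
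\[
\Tr(W\mathcal RW\mathcal R)=\sum_j(\xi-y_j)^{-2},\qquad\text{so}\qquad\mathbb E\,|\Tr(W\mathcal RW\mathcal R)|^{1/4}\le\hbar^{-C}.
\]
Suppose that at most $\hbar^{-C}$ matrices $W_\alpha$ are given, with all sums $W_\alpha+W_\beta$ admissible. By polarization,
\begin{equation}\label{polar}
\mathbb E\max_{\alpha,\beta}|\Tr(W_\alpha\mathcal RW_\beta\mathcal R)|^{1/4}\le\hbar^{-C}.
\end{equation}
We show that $\|\mathcal R\|^2\le\hbar^{-C}\max_{\alpha,\beta}|\Tr(W_\alpha\mathcal RW_\beta\mathcal R)|$.

In case (I), use the basis that defines $\hat V$. Each matrix unit $Y=|i\rangle\langle j|$ is a complex combination of the $W_\alpha$ with bounded coefficients, and $\Tr(Y\mathcal RY\mathcal R)=\mathcal R_{ji}^2$.

In case (II), $\hat H=W(H)$ for the linear map $W(f)=\mathsf Q(f)\otimes I+i\hbar\mathsf Q(Jf'')$. Let the $W_\alpha$ be the images of the real Fourier modes whose frequencies have components of size at most $3n$. Their sums are admissible by \eqref{line}. For $l\in\{0,1\}^{2M}$,
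\[
W(e_{k+2nl}+e_{k-2nl}-2e_k)=-32\pi^2i\hbar n^2\,\hat e_k\otimes Jll^T .
\]
The matrices $ll^T$ span the symmetric matrices. So for real unit vectors $u$, the matrix $Y_u=|i\rangle\langle j|\otimes Juu^T$ is a complex combination of the $W_\alpha$ with coefficients at most $\hbar^{-C}$. Let $\mathcal R_{ji}$ be the corresponding $2M\times2M$ block and $Z=\mathcal R_{ji}J$. Then
\[
\Tr(Y_u\mathcal RY_v\mathcal R)=(u^TZv)(v^TZu).
\]
If $Z\ne0$, this is a product of two nonzero polynomials in $(u,v)$, so it does not vanish identically. By compactness and homogeneity, its maximum modulus over unit vectors is at least $\|Z\|^2/C$. This proves the claimed inequality.

With \eqref{polar} we obtain $\mathbb E\|\mathcal R\|^{1/2}\le\hbar^{-C}$, uniformly in $z$. Integrate over $|z|\le A$, and apply the Markov inequality and the Borel--Cantelli lemma, for each integer $A$. Since $\|\hat H\|$ is almost surely bounded, Lemma \ref{growth}(a) applies. \qed

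\section{Proof of Lemma \ref{waveH}}\label{appC}

\emph{Known facts.} Let $\Psi$ be the Friedrichs quantization of functions on $S^*\mathcal M$ \cite{cdv}. It is a positive linear map into pseudodifferential operators of order $0$, and $\Psi(f)$ has principal symbol $f$. Write $A\equiv A'$ if $(A-A')(1+\Lambda)$ is bounded. The symbol calculus gives
\begin{equation}\label{calc}
\Psi(I)\equiv I,\qquad\Psi(f)\Psi(g)\equiv\Psi(fg),\qquad\Psi(a)\equiv a,\qquad i[\Lambda,\Psi(f)]\equiv\Psi(Xf).
\end{equation}
We also use the local Weyl law \cite[Section 29.1]{hormander} in two forms. First,
\begin{equation}\label{weyl1}
\|\Psi(f)1_{[y,y+1]}(\Lambda)\|_\HS^2\le Cy^{d-1}\big(\|f\|_{L^2}^2+y^{-1}|f|_r^2\big),\qquad y\ge1 .
\end{equation}
This is the smoothed trace asymptotics of $\Psi(f)^\dagger\Psi(f)$. Second, the projector $\Pi_0=1_{(R,R+L]}(\Lambda)$ has rank $N_0=C_{\mathcal M}m((R+L)^d-R^d)+O(R^{d-1})$, and for smooth $f$
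\begin{equation}\label{weyl2}
\Tr\Pi_0\Psi(f)=\frac{N_0}m\int\tr f\,d\mu+O(R^{d-1}).
\end{equation}
The remainders in \eqref{calc} and \eqref{weyl1} are controlled by finitely many derivatives of the symbols. This fixes $r$, and we take $\ell_0=\max(r+1,2d)$. Finally, the Markus--Matsaev theorem on bounded perturbations \cite{mm} (see also \cite{sj00,klein}) gives $N=N_0+O(R^{d-1})$. Thus $N\le C\bar N$, and $N$ is comparable to $\bar N$ if $L\to\infty$.

\emph{Localization of $\mathcal E$.} In the components $w_\pm=(w_1\pm w_2)/\sqrt2$,
\[
\mathcal K=\mathcal K_0-ia\begin{pmatrix}1&-1\\-1&1\end{pmatrix},\qquad\mathcal K_0=\diag(\Lambda,-\Lambda).
\]
Let $\Pi$ be the orthogonal projector onto $\mathcal E$. Choose an orthonormal basis $v_j$ of $\mathcal E$ in which $\mathcal K|_{\mathcal E}$ is upper triangular. Its strictly triangular part equals that of $\Pi(\mathcal K-\mathcal K^\dagger)\Pi$, so its Hilbert--Schmidt norm is at most $C\sqrt N$. This gives (H0), and also
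\[
\sum_j\|(\mathcal K_0-\re\tau_j)v_j\|^2\le CN .
\]
Let $\Pi_\rho=1_{(R-\rho,R+L+\rho]}(\mathcal K_0)$ for $0\le\rho<R$. It acts in the $+$ component only. Let $\Pi_-$ be the projector onto the $-$ component. The last inequality yields
\begin{equation}\label{loc}
\|(1-\Pi_\rho)\Pi\|_\HS\le\frac{C\sqrt N}\rho,\qquad\|\Pi_-\Pi\|_\HS+\|(1+\Lambda)^{-1}\Pi\|_\HS\le C\hbar\sqrt N .
\end{equation}

\emph{The quantization.} Let $\mathcal J(w_+,w_-)=w_++Yw_-$ with $Y=\frac i2a(1+\Lambda)^{-1}$. Since $[\Lambda,a]$ is bounded, $Y\Lambda+\Lambda Y\equiv ia$. Hence $\mathcal J\mathcal K\equiv(\Lambda-ia)\mathcal J$. Define the positive map
\[
\Op(f)=\Pi\mathcal J^\dagger\Psi(f)\mathcal J\Pi .
\]
Because $\mathcal E$ is invariant, $\hat H=\hbar\mathcal K\Pi$ on $\mathcal E$. By \eqref{calc},
\[
i(\Lambda-ia)^\dagger\Psi(f)-i\Psi(f)(\Lambda-ia)\equiv\Psi(Xf-af-fa)=\Psi(\mathcal Lf).
\]
So each remainder in (H1) is a sum of terms containing $(1+\Lambda)^{-1}\Pi$, $\Pi_-\Pi$ or their adjoints, multiplied by bounded operators. Now (H1) follows from \eqref{loc}.

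For (H2), insert $\Pi_\rho+(1-\Pi_\rho)$ between $\mathcal J$ and $\Pi$. By \eqref{weyl1} and \eqref{loc}, for fixed $\rho\ge1$,
\[
\|\Op(f)\|_2\le C_\rho\big(\|f\|_{L^2}+\hbar^{1/2}|f|_r\big)+C|f|_0/\rho .
\]
Let $\hbar\to0$ and then $\rho\to\infty$.

For (H3), let $L\to\infty$ and $\rho=\sqrt L$. By \eqref{loc} and the Weyl law, $\Tr\Pi(1-\Pi_0)\le CN/\rho^2+C\rho R^{d-1}=o(N)$. Therefore
\[
\|\Pi-\Pi_0\|_\HS^2=N_0-N+2\Tr\Pi(1-\Pi_0)=o(N),
\]
and $\Op(f)$ has the same limiting moments as $\Pi_0\Psi(f)\Pi_0$. Moreover $\|(1-\Pi_0)\Psi(f)\Pi_0\|_\HS^2=o(N)$. Indeed, the columns with frequency within $\rho$ of an end of the window contribute $O(\rho R^{d-1})$, and the others contribute at most $N_0\rho^{-2}\|[\Lambda,\Psi(f)]\|^2$. Hence $\Tr(\Pi_0\Psi(f)\Pi_0)^k=\Tr\Pi_0\Psi(f^k)+o(N)$, and \eqref{weyl2} gives (H3). \qed

\section{Proof of Lemma \ref{waveT}}\label{appD}

Fix $A\ge1$ and $|z|\ge1$. We write $\poly$ for a bound $C|z|^C$ that is uniform over $|a|_\ell\le A$. Let $p=2d$, and let $\|\cdot\|_{(p)}$ be the Schatten norm. Put
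\[
Q=\Lambda^2-z^2-2iza,\qquad\mathcal G=Q^{-1},\qquad\mathcal G_0=(1+\Lambda^2)^{-1},\qquad V=1+z^2+2iza .
\]
As before, inverses are set to zero where they do not exist. We have $\|\mathcal G_0\|_{(p)}<\infty$ and $\mathcal G=\mathcal G_0+\mathcal G_0V\mathcal G=\mathcal G_0+\mathcal GV\mathcal G_0$. The solution of $(\mathcal K-z)(u_1,u_2)=(f_1,f_2)$ is $u_2=\mathcal G(zf_2+\Lambda f_1)$, $u_1=(\Lambda u_2-f_1)/z$. It follows that
\begin{equation}\label{KG}
\|(\mathcal K-z)^{-1}\|+\|\mathcal G\|_{(p)}\le\poly\,(1+\|\mathcal G\|).
\end{equation}

\emph{Step 1: a large resolvent is detected by a trace.} We construct $\poly$ many smooth real diagonal matrix functions $w$, independent of $a$, such that $w\ge w_0=1/\poly$, $\|(1+\Lambda)^sw\|_{L^2}+|w|_0\le\poly$, and
\begin{equation}\label{detect}
\|\mathcal G\|^p\le\poly+C\max_w|\Tr(w\mathcal G)^p| .
\end{equation}
Write $g=\|\mathcal G\|$. We may assume that $g$ exceeds any prescribed $\poly$. Iterating the resolvent identities gives
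\[
\mathcal G=\mathcal G_1+F,\qquad\mathcal G_1=\sum_{j<2d}(\mathcal G_0V)^j\mathcal G_0,\qquad F=(\mathcal G_0V)^d\,\mathcal G\,(V\mathcal G_0)^d,
\]
with $\|\mathcal G_1\|_{(p)}\le\poly$. The operator $(\mathcal G_0V)^d$ maps $L^2$ to $H^{2d}\subset C^1$ with norm $\poly$, and $(V\mathcal G_0)^d$ is its transpose. So $F$ has a kernel with Lipschitz constant at most $P_1g$, where $P_1=\poly$. Since $a$ is real symmetric, $\mathcal G$ equals its transpose, and $F_{ij}(x,y)=F_{ji}(y,x)$.

Take a net in $\mathcal M$ of mesh $\rho=\theta/P_1$, where $\theta$ is a small constant. Since $\|F\|\ge g/2$, there are net points $x_1,x_2$ and indices $i_1,i_2$ with $|F_{i_1i_2}(x_1,x_2)|\ge c_1g$, where $c_1>0$ depends only on $m$ and $\mathcal M$. The $2\times2$ matrix $\Phi_{\alpha\beta}=F_{i_\alpha i_\beta}(x_\alpha,x_\beta)$ is symmetric, and $\|\Phi\|\ge c_1g$.

Let $D$ range over $\diag(1,0)$, $\diag(0,1)$ and $I$. If the three traces $\Tr(D\Phi)^p$ vanish, then $\Phi_{11}=\Phi_{22}=0$ and, $p$ being even, $2\Phi_{12}^p=0$. By compactness and homogeneity,
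\[
\max_D|\Tr(D\Phi)^p|\ge c_2\|\Phi\|^p,\qquad c_2>0 .
\]

For each net point $x$, fix a real smooth bump $\chi_x$ of unit $L^2$ norm, supported within distance $\rho$ of $x$, with each derivative bounded by $\poly$. Define $\mathcal Cu=(\chi_{x_1}u_{i_1},\chi_{x_2}u_{i_2})\in L^2(\mathcal M)^2$. Then $w_D=\mathcal C^\dagger D\mathcal C$ is multiplication by a nonnegative diagonal matrix, and $\Tr(w_D\mathcal G)^p=\Tr(D\mathcal C\mathcal G\mathcal C^\dagger)^p$.

By the Lipschitz bound, $\mathcal CF\mathcal C^\dagger$ is within $C\theta g$, in Hilbert--Schmidt norm, of the operator with blocks $\Phi_{\alpha\beta}|\chi_{x_\alpha}\rangle\langle\chi_{x_\beta}|$. That operator acts as $\Phi$ on the orthonormal pair $(\chi_{x_1},0)$, $(0,\chi_{x_2})$, and as zero on its complement. Also $\|\mathcal C\mathcal G_1\mathcal C^\dagger\|_{(p)}\le\poly\le\theta g$. The H\"older inequality for Schatten norms gives
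\[
|\Tr(w_D\mathcal G)^p-\Tr(D\Phi)^p|\le C\theta\|\Phi\|^p .
\]
For small $\theta$ this proves \eqref{detect} with the functions $w_D$. By \eqref{KG}, replacing $w_D$ by $w=w_D+w_0$ changes the trace by at most $w_0\,\poly\,g^p$. So \eqref{detect} survives if $w_0=1/\poly$ is small enough. The family consists of these $w$, for all choices of net points, indices and $D$.

\emph{Step 2: the trace is rarely large.} Fix $w$ in the family and $a$ with $|a|_\ell\le A$. Let $Q_\xi$ and $\mathcal G(\xi)$ correspond to the damping $a+\xi w$, and put $\xi_1=(2A+1)/w_0$. We claim that
\begin{equation}\label{avg}
\int_{-\xi_1}^{\xi_1}|\Tr(w\mathcal G(\xi))^p|^{1/2p}\,d\xi\le\poly .
\end{equation}
One has
\[
\im\big(z^{-1}\langle u,Q_\xi u\rangle\big)=-\im z\,\big(|z|^{-2}\|\Lambda u\|^2+\|u\|^2\big)-2\langle u,(a+\xi w)u\rangle .
\]
Take $\xi_*=\xi_1$ if $\im z\ge0$, and $\xi_*=-\xi_1$ otherwise. At $\xi_*$ the right side has modulus at least $2\|u\|^2$. As $Q_{\xi_*}$ is Fredholm of index zero, it is invertible and $\|\mathcal G(\xi_*)\|\le1$. The resolvent identity then gives $\|Z\|_{(p)}\le\poly$ for $Z=2izw\mathcal G(\xi_*)$. By the Weyl inequality \cite{simon}, the nonzero eigenvalues of $Z$ satisfy $\sum|\lambda_j|^p\le\poly$.

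Now $2izw\mathcal G(\xi)=Z(1-(\xi-\xi_*)Z)^{-1}$, so the Lidskii theorem \cite{simon} gives
\[
(2iz)^p\Tr(w\mathcal G(\xi))^p=\sum_j(y_j-\xi)^{-p},\qquad y_j=\xi_*+1/\lambda_j .
\]
The terms with $|\lambda_j|\le1/4\xi_1$ add up to at most $2^p\sum|\lambda_j|^p$ in modulus. There are at most $\poly$ other terms, and each contributes at most $\int_{-\xi_1}^{\xi_1}|\xi-y_j|^{-1/2}d\xi\le4\sqrt{\xi_1}$ to the integral. This proves \eqref{avg}.

\emph{Step 3: conclusion.} By \eqref{line}, the random damping is $a'+\xi w$, where $\xi$ is independent of $a'$ and has density at most $\poly$. Given $a'$, any two values of $\xi$ for which $|a|_\ell\le A$ differ by at most $\xi_1$. So \eqref{KG}, \eqref{detect} and \eqref{avg} give
\[
\mathbb E\big[1_{\{|a|_\ell\le A\}}\|(\mathcal K-z)^{-1}\|^{1/2}\big]\le C|z|^{C},\qquad|z|\ge1 .
\]
Integrate this against $|z|^{-C-3}d^2z$, for each integer $A$. By the Fubini theorem, almost surely there is $C'$ such that
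\[
\int_{1\le|z|\le\rho}\|(\mathcal K-z)^{-1}\|^{1/2}d^2z\le C'\rho^{C'}\qquad\text{for all }\rho\ge1 .
\]
The resolvent of $\mathcal K|_{\mathcal E}$ is a restriction of that of $\mathcal K$, so it obeys the same bound. For $R>2$ it is holomorphic in $|z|\le2$, so by subharmonicity the unit disc contributes only a constant. After rescaling by $\hbar$ and using (H0), Lemma \ref{growth}(a) shows that $\hat H$ is tame. \qed

\end{document}
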